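\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\bigskip}

\begin{document}

\title{\bf Lusternik--Schnirelmann category of complexes with few vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrule
\bigskip

{\small
\noindent{\bf Abstract}

\bigskip

Let $K$ be a connected $d$-dimensional simplicial complex on $N$ vertices. We show that the Lusternik--Schnirelmann category of $K$ is at most $d^{1/\ell}(\log N)^{C\ell}$ for every $\ell\geq 1$, where $C$ is an absolute constant. In particular, the category and the cup-length of $K$ are at most $N^{o(1)}$. The best general estimate so far was of order $\sqrt N$. Thus no family of spaces of unbounded category can be triangulated with a number of vertices polynomial in the category.

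On the way we prove that every map from $K$ to a $k$-type factors through a complex of dimension at most $k^{1+1/\ell}(\log N)^{C\ell}$. The earlier bound was $2^{O(k^2)}\log^2N$, and the exponent of $k$ cannot be less than $1$.
}

\bigskip
\hrule

\section{Introduction and results}

Simplicial complexes are assumed to be finite, and a complex and its geometric carrier are denoted by the same letter. If $K$ has vertex set $V$ and $U\subseteq V$, then $K[U]$ is the subcomplex induced on $U$, and $K[V\setminus U]$ is its {\em simplicial complement}. Logarithms are natural. The letters $C$ and $c$ denote positive absolute constants.

The {\em category} $\cat(f)$ of a map $f$ from $X$ to a path connected space is the least $m$ such that $X$ is covered by $m+1$ open sets on each of which $f$ is null-homotopic. The {\em Lusternik--Schnirelmann category} $\cat(X)$ is the category of the identity map. It is at least the {\em cup-length} of $X$ over any ring, that is, the largest number of cohomology classes of positive degree whose product is non-zero. A {\em $k$-type} is a CW complex whose homotopy groups vanish in all degrees greater than $k$.

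By passing repeatedly to the simplicial complement of a largest face, one sees that a complex of category $m$ has at least $\binom{m+2}{2}$ vertices. This bound is due to Arnoux and Marin \cite{am} for the cup-length and to Govc, Marzantowicz and Pave\v{s}i\'{c} \cite{gmp} for the category. It is one of the few general lower bounds for the size of a triangulation (see \cite{aak}). It leaves open whether the least number of vertices needed for category $m$, or for cup-length $m$, is quadratic in $m$, or at any rate polynomial. We show that it is not.

\begin{theo}\label{t1}
Let $K$ be a connected simplicial complex with $N\geq 3$ vertices, homotopy equivalent to a simplicial complex of dimension at most $d$, where $d\geq 1$. Then, for every integer $\ell\geq 1$,
$$
\cat(K)\leq d^{\,1/\ell}(\log N)^{C\ell}.
$$
\end{theo}

The same proof gives the following.

\begin{theo}\label{t2}
Let $K$ be a simplicial complex with $N\geq 3$ vertices and let $k,\ell\geq 1$ be integers. Then there is a map $j$ from $K$ to a complex of dimension at most $k^{1+1/\ell}(\log N)^{C\ell}$ such that every map from $K$ to a $k$-type factors through $j$ up to homotopy.
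\end{theo}

As lower bounds for the number of vertices, we obtain:

\begin{cor}\label{t3}
Let $K$ be a connected $N$-vertex simplicial complex whose category or cup-length is at least $m\geq 3$.
\begin{enumerate}
\item[$(a)$] We have $N\geq m^{\,c\log m/\log\log m}$.
\item[$(b)$] If $K$ is homotopy equivalent to a simplicial complex of dimension at most $m^A$, where $A\geq 1$, then $N\geq \exp(m^{c/A})$.
\end{enumerate}
\end{cor}

\begin{cor}\label{t4}
Let $m\geq 3$, $A\geq 1$ and $1\leq k\leq m^A$. Let $X$ be a product of $m$ spheres of dimensions between $1$ and $k$, or the Stiefel manifold of $m$-frames in $\RR^{m+k}$, or the space of $m+1$ distinct labelled points in $\RR^{k+1}$. Then every simplicial complex homotopy equivalent to $X$ has at least $\exp(m^{c/A})$ vertices.
\end{cor}

\begin{remark}
{\rm The closest earlier work is that of Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite{f}. They proved the factorization in Theorem \ref{t2} with the dimension bound $2^{O(k^2)}\log^2N$. From it they deduced superpolynomial vertex bounds for projective spaces, tori and many other spaces whose topology is detected in low degrees. For fixed $k$ their power of $\log N$ is better than ours. However, their bound exceeds $N$ once $k$ is a large multiple of $\sqrt{\log N}$, so it does not bound the category or the cup-length of a general complex. For instance, it says nothing about the $(m-1)$-connected manifolds $(S^m)^m$ and $V_m(\RR^{2m})$. To our knowledge, only polynomial lower bounds were known for these.}
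\end{remark}

\begin{remark}
{\rm The boundary of the $(k+1)$-simplex shows that the exponent of $k$ in Theorem \ref{t2} cannot be less than $1$. By \cite{f}, which improves on \cite{aak}, the space $\RR P^m$ has a triangulation with $\exp(O(\sqrt m))$ vertices. So a power of $\log N$ is needed in both theorems, and Corollary \ref{t3}\,$(b)$ is sharp apart from the exponent of $m$. We do not know whether part $(a)$ is close to the truth.}
\end{remark}

\begin{remark}
{\rm Bagchi and Datta \cite{bd} recognise a sphere by splitting it into an induced ball and a simplicial complement which has too few vertices to carry any topology. We study a loosely similar splitting of the subcomplex induced on a random set of about $k\log^2N$ vertices. Consider the distributions for which this random subcomplex usually splits into a simplex and a small complement, the complement being selected by a local rule. In Sections 3 and 4 we show that maps from $K$ to $k$-types extend over the space of these distributions and rules. In Section 5 we show that this space has small homotopy dimension.

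The idea of bounding a homotopy dimension by Morse theory on a simplex, with an entropy term and a Hilbert--Schmidt estimate, is from \cite{f}. Moving along eigenvectors of a Hessian, as in Lemma \ref{round}, was suggested by \cite{su}. Lemma \ref{row} is a level-one inequality in the spirit of \cite{t,kllm}, and Lemma \ref{step} is a variant of an argument of Dranishnikov \cite{d}.}
\end{remark}

\section{Preliminaries and Definitions.}

For a vector $z$ and a set $T$ of indices we write $z^T=\prod_{a\in T}z_a$. A polynomial is called {\em positive} if it has the form $\sum_T\theta_Tz^T$ with all $\theta_T\geq 0$. The $j$-skeleton of a complex $Y$ is denoted by $Y^{(j)}$.

We use two facts from obstruction theory. A map from $Y^{(k+1)}$ to a $k$-type extends over $Y$. Two maps from $Y$ to a $k$-type are homotopic if their restrictions to $Y^{(k+1)}$ are homotopic. We also need the following known results.

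\begin{prop}\label{morse}
Let $F$ be a smooth function on a manifold without boundary, and let $b$ be a regular value such that $W=\{F\leq b\}$ is compact. Suppose that at each critical point in $W$ the Hessian has at most $D$ non-positive eigenvalues. Then $W$ is homotopy equivalent to a simplicial complex of dimension at most $D$.
\end{prop}

Indeed, a sufficiently $C^2$-close Morse function which agrees with $F$ near $\partial W$ has all its indices at most $D$ (see \cite[Theorem 3.5, Corollary 6.8]{m} and \cite[Section 2.1]{f}).

\begin{prop}[Frankston, Kahn, Narayanan and Park \cite{fknp}]\label{spread}
There is an absolute constant $C_0\geq 1$ with the following property. Let $\nu$ be a probability measure on the subsets of size at most $n$ of a finite set, where $n\geq 2$. Suppose $\nu\{S:S\supseteq T\}\leq\kappa^{|T|}$ for all $T$, where $C_0\kappa\log n\leq 1$. Choose each element independently with probability $C_0\kappa\log n$. Then, with probability at least $1/2$, the chosen set contains a member of the support of $\nu$.
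\end{prop}

\begin{prop}[Kim and Vu \cite{kv}]\label{kimvu}
Let $Z$ be a positive polynomial of degree at most $s$ in $M$ independent $\{0,1\}$-valued random variables. Let $E'(Z)$ be the largest expectation of a partial derivative of $Z$ of order at least $1$, and put $E(Z)=\max\{\EE Z,E'(Z)\}$. Then, for $\tau>1$,
$$
\Pr\Big(|Z-\EE Z|>8^s\sqrt{s!}\,\tau^s\sqrt{E(Z)E'(Z)}\Big)\leq 2e^2e^{-\tau}M^{s-1}.
$$
\end{prop}

\begin{prop}[McDiarmid \cite{mc}]\label{mcd}
Let $Z$ be a function of independent random variables which changes by at most $c_i$ when the $i$-th variable is changed. Then $\Pr(|Z-\EE Z|\geq\tau)\leq 2\exp(-2\tau^2/\sum c_i^2)$ for $\tau>0$.
\end{prop}

\noindent{\bf Question.} Is the category of a connected $N$-vertex complex bounded by a power of $\log N$, whatever its dimension?

\section{Rounding in families.}

Here we show that a family of vectors with small entries can be concentrated, continuously in the parameter, while a positive polynomial stays below $1$. The total mass required is only linear in the dimension of the family.

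\begin{lemma}\label{round}
Let $Y$ be a simplicial complex and $n\geq 8$. For $y\in Y$, let $\Theta_y$ be a positive polynomial in $n$ variables and let $z^0(y)\in[0,1]^n$, both continuous in $y$. Put $\rho(y)=\sum_az^0_a(y)$. Suppose that $\Theta_y(z^0(y))\leq 1/2$ for all $y$, and that $\rho\geq 10^5(j+1)\log n$ on every closed $j$-simplex of $Y$. Then there is a continuous map $z\colon Y\to[0,\infty)^n$ such that, for all $y$,
\begin{enumerate}
\item[$(a)$] $z(y)$ and $z^0(y)$ have the same support,
\item[$(b)$] $\Theta_y(z(y))<1$, and
\item[$(c)$] more than $10^{-5}\rho(y)$ coordinates of $z(y)$ exceed $3$.
\end{enumerate}
\end{lemma}

\pf Fix a smooth function $\kappa\colon[0,\infty)\to[0,3]$ with $\kappa(u)=u$ for $u\leq 2$ and $\kappa(u)\geq 2$ for $u\geq 2$. Write $\sigma=\rho/144$, $u_a=z_a/144$, $|z|=\sum z_a$ and $p_0=1+1/\log n$. For $p\in[p_0,2]$ put
$$
\psi=\sum_a\kappa(u_a)^p,\qquad
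J(y,p,z)=\psi\cdot\big(1-\Theta_y(z)\big)\Big(2-\frac{|z|}{\rho}\Big)-\frac{\sigma}{6}.
$$
Let $E$ be the set of all $(y,p,z)$ with $z\geq 0$, $\Theta_y(z)\leq 1$, $|z|\leq 2\rho$ and $J\geq 0$. It is compact, and on it we have $\Theta_y(z)<1$, $|z|<2\rho$ and $\psi\geq\sigma/12$.

At $(y,p_0,z^0(y))$, convexity gives $\psi\geq n(\sigma/n)^{p_0}\geq\sigma/e$. So this point is in $E$. At a point of $E$ with $p=2$, the coordinates $z_a\leq 3$ contribute at most $(3/144)\cdot 2\sigma=\sigma/24$ to $\psi$. Each of the others contributes at most $9$, so there are at least $\sigma/216>10^{-5}\rho$ of them. It is therefore enough to raise $p$ from $p_0$ to $2$, changing $z(y)$ so that it stays continuous, keeps its support and satisfies $(y,p,z(y))\in E$.

Let $\nabla$ and $H$ be the gradient and the Hessian at $w=0$ of the function $w\mapsto J(y,p,(z_ae^{w_a})_a)$. These and $\partial_pJ$ are continuous in $(y,p,z)$, even where some $z_a$ vanish.

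\medskip

\noindent{\sf Claim:} Let $(y,p,z)\in E$, with $y$ in a closed $j$-simplex. If $\nabla=0$ and $\partial_pJ\leq 0$, then $H$ has at least $j+2$ positive eigenvalues.

\smallskip

Let $A=\{a:0<u_a<2\}$. By assumption $\sum\kappa(u_a)^p\log\kappa(u_a)\leq 0$, and each term with $a\in A$ is at least $-1/e$. So the indices outside $A$ contribute at most $|A|/(e\log 2)\leq|A|$ to $\psi$. Those in $A$ contribute at most $4|A|$. Hence $|A|\geq\psi/5\geq\sigma/60$.

Since $\nabla=0$, the matrix $H$ is a positive multiple of the Hessian of $\log(J+\sigma/6)$. Write $\Theta_y=\sum\theta_Tz^T$ and, for $a,b\in A$, put
$$
f_a=\frac{pu_a^p}{\psi},\qquad g_a=\frac{z_a}{2\rho-|z|},\qquad
M_{ab}=\frac{1}{1-\Theta_y(z)}\sum_{T\ni a,b}\theta_Tz^T.
$$
The matrix $M$ is positive semidefinite, and $\nabla=0$ gives $M_{aa}=f_a-g_a$. On $\RR^A$ the Hessian of $\log(J+\sigma/6)$ is $D-M$ minus the squares of three linear forms, where $D$ is diagonal with entries $pf_a-g_a>0$. As $pM_{aa}\leq D_{aa}$, the trace of $D^{-1/2}MD^{-1/2}$ is at most $|A|/p$. So at most $|A|/p$ of its eigenvalues are $\geq 1$. Thus the number of positive eigenvalues of $H$ is at least
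$$
|A|(1-1/p)-3\geq\frac{\sigma}{120\log n}-3\geq j+2.
$$
This proves the claim.

\medskip

For a closed $j$-simplex $\tau$, let $\mu_\tau$ be the $(j+2)$-nd largest eigenvalue of $H$. By the claim and compactness there is $\gamma>0$ such that
\begin{equation}\label{three}
\max\{\|\nabla\|,\ \partial_pJ,\ \mu_\tau\}\geq 2\gamma
\end{equation}
for every $\tau$ and every point of $E$ with $y\in\tau$. Fix $\beta>0$ with $\beta|\partial_pJ|\leq\gamma/4$ on $E$. Let $\delta>0$ be small, with $(2-p_0)/(\beta\delta^2)$ an integer. Suppose $z(y)$ has been found for some $p$. We pass to $p+\beta\delta^2$.

Let $Y'$ be the union over all $\tau$ of the closed sets $\{y\in\tau:\mu_\tau\geq 2\gamma\}$. Approximate the family $H-\delta^{-4}\nabla\nabla^{\sf T}$ to within $\gamma/4$ in operator norm by a piecewise linear family $H'_y$ of symmetric matrices. Let $\Pi_y$ be the positive part of $H'_y-\frac32\gamma\,{\rm Id}$. If $y$ lies in a $j$-simplex $\tau$ and $\mu_\tau\geq 2\gamma$, then $\Pi_y$ has rank at least $j+1$. The set
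$$
\{(y,w)\in\tau\times\RR^n:\ {\rm rank}\,\Pi_y\geq j+1,\ \Pi_yw=0\}
$$
is semialgebraic of dimension at most $n-1$. So there is a single vector $w$ with $\Pi_yw\neq 0$ for all $y\in Y'$. Let $\eta>0$ be a lower bound for $\|\Pi_yw\|$ on $Y'$, and put $\xi(y)=\Pi_yw/\max\{\|\Pi_yw\|,\eta\}$. Then $\xi$ is continuous, $\|\xi\|\leq 1$ with equality on $Y'$, and
$$
H(\xi,\xi)-\delta^{-4}\langle\nabla,\xi\rangle^2\geq\gamma\|\xi\|^2.
$$
In particular $\langle\nabla,\xi\rangle=O(\delta^2)$.

Now replace $z_a$ by $z_a\exp(\delta\nabla_a+\delta\xi_a)$ and $p$ by $p+\beta\delta^2$. By Taylor's formula, $J$ changes by at least
$$
\tfrac12\delta\|\nabla\|^2+\tfrac12\gamma\delta^2\|\xi\|^2+\beta\delta^2\partial_pJ-o(\delta^2),
$$
where the error is uniform on $E$. (Terms of size $O(\delta^2\|\nabla\|)$ are at most $\frac12\delta\|\nabla\|^2+O(\delta^3)$.) By (\ref{three}), this change is positive if $\delta$ is small enough. For small $\delta$ the inequalities $\Theta_y(z)<1$ and $|z|<2\rho$ also persist. The bound required of $\delta$ is the same at every step. So we remain in $E$ and reach $p=2$ after finitely many steps. \eop

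\section{Random induced subcomplexes.}

Let $K$ have vertex set $V$, with $|V|=N\geq 3$. We regard $K$ as a subcomplex of the simplex $\Delta$ of probability vectors on $V$. Put $C_2=5\cdot 10^5C_0$. Let $n=N^{c_0}$ and $\La=\log n$, where the integer $c_0$ is an absolute constant so large that
$$
C_2(N+2)\La^2\leq n^{1/4}.
$$
Let $\Omega=V\times\{1,\dots,n/N\}$. A non-empty subset of $\Omega$ is {\em bad} if its projection to $V$ is not a face of $K$.

Fix an integer $\ell\geq 1$ and a number $L$ with
\begin{equation}\label{L}
\La^{C_1\ell}\leq L\leq n,
\end{equation}
where $C_1$ is a large absolute constant, to be determined in Section 5. Then $\ell\leq\La$ and $L\geq 10^7\La$. A non-empty subset of $\Omega$ is {\em small} if it has at most $\ell$ elements. There are at most $n^\ell$ small sets. From now on the letters $I$ and $J$ always denote small sets.

Let $1\leq r\leq n^{1/4}$ and $x\in\Delta$, and let $q=(q_I)$ be a family of numbers in $(0,1)$. For $a=(v,i)\in\Omega$ put $t_a=rNx_v/n$. Then $\sum t_a=r$, $t_a\leq n^{-1/2}$ and $\sum t_a^2\leq n^{-1/4}$. Form a random set $X\subseteq\Omega$ by including each $a$ with probability $t_a$, and {\em mark} each small set $I$ with probability $q_I$, all these choices being independent. A set is {\em live} if it is contained in $X$ and contains no marked set. We say that there is {\em failure} if some bad set is live, and we write $P$ for the probability of failure. When there is no failure, deleting the marked sets that lie in $X$ leaves a set which spans a simplex of $K$.

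Put $p_I=1-q_I$, $b_I=-\log p_I$ and $p(T)=\prod_{I\subseteq T}p_I$. Let $q_0=n^{-10\ell}$ and define
$$
\vartheta(s)=\log\frac{s}{1-s}-\log\frac{q_0}{1-q_0},\qquad
R(s)=\int_{q_0}^s\frac{\vartheta(u)}{1-u}\,du\quad(q_0/2\leq s<1).
$$
Extend $R$ smoothly to $(0,1)$ so that $R'<0$ on $(0,q_0)$ and $R(s)\to\infty$ as $s\to 0$. Then $R$ is non-negative and proper, and $R(q_0)=0$. If $\vartheta(s)\leq 1$ then $s\leq-\log(1-s)\leq 3q_0$. It follows that
\begin{equation}\label{bR}
q_I\leq b_I\leq R(q_I)+3q_0 .
\end{equation}
Finally, put $\la_i=L^i/(10r\La)$ for $i\geq 0$, so that $\la_0\geq 1/n$, and define
$$
F_r(x,q)=P+\sum_I\la_{|I|}\,t^IR(q_I)+\frac{1}{10\La}\sum_{v\in V}x_v\log(Nx_v).
$$
Each of the three terms is continuous, non-negative and non-decreasing in $r$. If $x\in K$ and all $q_I$ equal $q_0$, then $F_r\leq 1/10$.

A {\em cover} is a non-negative function $g$ on the non-empty subsets of $\Omega$ such that $\sum_{T\subseteq S}g(T)\geq 1$ for every bad set $S$. Put $B=5C_0\La$.

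\begin{lemma}\label{cover}
If $P<1/4$, then there is a cover $g$ with $\sum_Tg(T)\,p(T)\,(t/B)^T<1/4$.
\end{lemma}

\pf Suppose not. By linear programming duality there is a probability measure $\nu$ on the bad sets such that
$$
\nu\{S:S\supseteq T\}\leq 4\,p(T)(t/B)^T\quad\mbox{for all }T\neq\emptyset .
$$
We may discard the points with $t_a=0$. Let $H$ tend to infinity, everything else being fixed, and replace each $a$ by $n_a=\lfloor t_aH\rfloor$ copies. A {\em lift} of a set $T$ consists of one copy of each element of $T$. Mark every lift of every $I$ independently with probability $q_I$, and call a lift {\em intact} if it contains no marked lift.

Let $T\subseteq S$, let $\widetilde T$ be a lift of $T$, and condition on $\widetilde T$ being intact. Among the lifts of $S$ containing $\widetilde T$, the proportion of intact ones has mean $p(S)/p(T)$. For $I\subseteq S$ with $I\not\subseteq T$, the marks of $\prod_{a\in I\setminus T}n_a$ lifts of $I$ affect this proportion, each by at most the reciprocal of that number. The sum of the squares of these effects is $O(1/H)$. By Proposition \ref{mcd}, a deviation of $H^{-1/4}$ has probability exponentially small in $\sqrt H$. There are only polynomially many pairs $(\widetilde T,S)$, so with probability $1-o(1)$ no such deviation occurs.

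In that case give each intact lift of $S$ the weight $\nu(S)/(p(S)\prod_{a\in S}n_a)$. The total weight is $1+o(1)$. The weight of the lifts containing a given non-empty intact lift $\widetilde T$ is
$$
(1+o(1))\,\frac{\nu\{S:S\supseteq T\}}{p(T)\prod_{a\in T}n_a}\leq(4+o(1))(BH)^{-|T|}.
$$
After normalising, Proposition \ref{spread} applies with $\kappa=5/(BH)$. So, if each copy is chosen independently with probability $1/H$, then an intact lift of a bad set is chosen with probability at least $1/2-o(1)$.

Two copies of the same point are chosen with probability at most $\sum t_a^2\leq 1/8$. If we keep only the first chosen copy of each point, we obtain the original random model with each $t_a$ replaced by a number at most $t_a$. Since $P$ is non-decreasing in $t$, we get $P\geq 3/8-o(1)$, a contradiction. \eop

\begin{lemma}\label{extend}
Let $Y$ be a simplicial complex, and let $x$, $q$ and $r$ depend continuously on $y\in Y$. Suppose that $F_r(x,q)<1/4$ everywhere, and that $r\geq C_2(j+1)\La^2$ on every closed $j$-simplex. Then there is a map $\varphi\colon Y\to K$ such that the support of $\varphi(y)$ is contained in that of $x(y)$ for all $y$.
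\end{lemma}

\pf The inequality in Lemma \ref{cover} is an open condition on $y$ and a convex condition on $g$. So a partition of unity gives a continuous family of covers $g_y$ satisfying it. Put $z^0=t/B$, $\rho=r/B$ and
$$
\Phi(z)=\sum_Tg_y(T)\,p(T)\,z^T,\qquad
d_a(z)=\sum_{I\ni a}b_I\,z^{I\setminus\{a\}},\qquad
\Psi(z)=\sum_az_ad_a(z).
$$
Then $\Phi(z^0)<1/4$. From $|I|\leq B^{|I|-1}$, (\ref{bR}) and $F_r<1/4$ we get
$$
\Psi(z^0)\leq\frac1B\sum_Ib_It^I\leq\frac1B\Big(\frac1{4\la_1}+1\Big)
=\rho\Big(\frac{5\La}{2L}+\frac1r\Big)\leq\frac{10^{-5}\rho}{4}.
$$
Hence Lemma \ref{round} applies to $\Theta_y=\Phi+10^5\Psi/\rho$. Let $z=z(y)$ be the map it provides, and put
$$
A=\{a\in\Omega:\ z_a>3,\ d_a(z)<1\}.
$$
Since $\Psi(z)<10^{-5}\rho$, part $(c)$ of that lemma shows that $A\neq\emptyset$. For $T\subseteq A$ we have $\sum_{I\subseteq T}b_I\leq\sum_{a\in T}d_a(z)\leq|T|$, and hence $p(T)z^T\geq 1$. So $\sum_{T\subseteq A}g_y(T)\leq\Phi(z)<1$, and $A$ is not bad.

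Give each $a\in A$ the weight $(z_a-3)(1-d_a(z))$, and all other points the weight $0$. These weights are continuous in $y$. Projecting them to $V$ and normalising, we obtain the required point $\varphi(y)\in K$. \eop

\section{Critical points.}

In this section we bound the number of non-positive eigenvalues of the Hessian of $F_r$. We fix $r$ with
\begin{equation}\label{top}
L^\ell\geq 10r\La .
\end{equation}
We also fix a point $(x,q)$, with $x$ in the interior of $\Delta$, at which $F_r<1/4$ and $\partial F_r/\partial q_I=0$ for all $I$.

We write $u\lesssim v$ if $u\leq\La^{C\ell}v$, where $C$ is an absolute constant independent of $C_1$. Only finitely many such constants occur below. We take $C_1$ so large that each quantity shown to be $\lesssim 1/L$ is at most $1/4$.

For a non-empty set $W\subseteq\Omega$, let $A_W$ be the event that there is failure and that every live bad set contains $W$. Put
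$$
\pi(W)=\Pr(A_W\mid W\subseteq X)=\Pr(A_W)/t^W .
$$
The function $P$ is affine in each $t_a$ and in each $q_I$, and
\begin{equation}\label{russo}
t_a\frac{\partial P}{\partial t_a}=\Pr(A_{\{a\}}),\qquad
p_I\frac{\partial P}{\partial q_I}=-\Pr(A_I),\qquad
p_I\frac{\partial F_r}{\partial q_I}=t^I\big(\la_{|I|}p_IR'(q_I)-\pi(I)\big).
\end{equation}
So at our point we have $q_I\geq q_0$ and $\pi(I)=\la_{|I|}\vartheta(q_I)$.

Call $I$ {\em active} if $\vartheta(q_I)\geq 1$. If $I$ is not active then $q_I\leq 3q_0$. If $I$ is active then $p_I\geq\pi(I)\geq\la_{|I|}\geq 1/n$. In both cases $\vartheta(q_I)\lesssim 1$ and $R(q_I)\leq\vartheta(q_I)b_I\lesssim q_I$. By (\ref{top}) we have $\la_i\geq 1$ for $i>\ell$. Therefore
\begin{equation}\label{pi}
\pi(W)\lesssim\la_{|W|}\quad\mbox{for every non-empty }W\subseteq\Omega .
\end{equation}
Put $m_I=t^Iq_I$. From (\ref{bR}) and $F_r<1/4$ we get
\begin{equation}\label{mass}
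\sum_I\la_{|I|}m_I\leq 1 .
\end{equation}

We shall use Proposition \ref{kimvu} in the following form. Let $Z\leq n^\ell$ be a positive polynomial of degree at most $\ell+1$ in the indicators of the points of $X$ and of the marks. Suppose $E'(Z)\leq 1$. Taking $\tau=10\ell^2\La$, we see that $|Z-\EE Z|\lesssim 1+\sqrt{\EE Z}$ outside an event of probability at most $n^{-\ell-1}$. Hence, for every event $A$,
\begin{equation}\label{corr}
\big|\EE(Z1_A)-\EE Z\cdot\Pr(A)\big|\lesssim\big(1+\sqrt{\EE Z}\big)\big(\Pr(A)+1/n\big).
\end{equation}
This also holds after conditioning on a given set being contained in $X$.

\begin{lemma}\label{global}
Let $\emptyset\neq T\subseteq W$ and $|W|\leq 2\ell$. Then
\begin{enumerate}
\item[$(a)$] $\Pr(A_T\mid W\subseteq X)\lesssim\la_{|W|}$, and
\item[$(b)$] $\Pr(A_T\mid W\subseteq X,\ J\mbox{ is marked})\lesssim\la_{|W|-1}$ for every $J\subseteq W$.
\end{enumerate}
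\end{lemma}

\pf Suppose $A_T$ occurs and $W\subseteq X$. Choose a minimal set $W'$, with $T\subseteq W'\subseteq W$, such that there is still failure after $W\setminus W'$ is removed from $X$. After this removal every live bad set contains $T$, and by minimality it contains $W'\setminus T$. So $A_{W'}$ occurs after the removal. For a given $W'$ this has probability
$$
\Pr(A_{W'}\mid X\cap W=W')\leq 2^{|W|}\pi(W').
$$
Summing over $W'$ and using (\ref{pi}), we get $(a)$. If $J$ is marked then $J\not\subseteq W'$. In that case $W'\neq W$, and the mark on $J$ has no effect after the removal. This gives $(b)$. \eop

\begin{lemma}\label{codeg}
Let $S\neq\emptyset$ and $|S|<j\leq\ell$. Let $d(S)$ be the sum of $t^{I\setminus S}$ over the active sets $I\supseteq S$ of size $j$. Then $d(S)\lesssim L^{|S|-j}$.
\end{lemma}

\pf Fix $j$ and use downward induction on $|S|$. Condition on $S\subseteq X$, and let $Z$ be the number of these sets $I$ which lie in $X$. Then $\EE Z=d(S)$. The induction hypothesis is used only to ensure that $E'(Z)\leq 1$, so the implied constant does not grow. Since $A_I$ implies both $A_S$ and $I\subseteq X$, it follows from (\ref{corr}) and (\ref{pi}) that
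$$
\la_j\,d(S)\leq\sum_It^{I\setminus S}\pi(I)\leq\EE(Z1_{A_S})\lesssim(1+d(S))\,\la_{|S|}.
$$
Thus $d(S)/(1+d(S))\lesssim L^{|S|-j}\leq 1/L$. Hence $d(S)\leq 1$, and the lemma follows. \eop

The sets which are not active have $q_I\leq 3q_0$. So, for $S\neq\emptyset$ and $j>|S|$, we obtain
\begin{equation}\label{cod}
\sum_{I\supseteq S,\ |I|=j}q_I\,t^{I\setminus S}\lesssim L^{|S|-j},\qquad
\sum_{I\supseteq S}\la_{|I|}m_I\lesssim\la_{|S|}\,t^S .
\end{equation}

Join two active sets contained in $X$ if they intersect. The components of the resulting random graph are called {\em clusters}.

\begin{lemma}\label{cluster}
Let $I$ be active, and let $s_I$ be the number of sets in its cluster. Then $\EE(s_I1_{A_I})\lesssim\la_{|I|}t^I$.
\end{lemma}

\pf Condition on $I\subseteq X$ and put $h=\lceil(\ell+1)\La\rceil$. Consider sequences $I=I_0,I_1,\dots,I_h$ of active sets in $X$ in which each set meets the union of its predecessors without being contained in it. At each step there are at most $(h\ell)^\ell\lesssim 1$ choices for this intersection. By Lemma \ref{codeg}, each step multiplies the expected number of sequences by a factor $\lesssim 1/L$. So such a sequence exists with probability at most $4^{-h}\leq n^{-\ell-1}$.

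If there is no such sequence, then the cluster of $I$ covers at most $h\ell$ points, and so $s_I\leq(h\ell)^\ell\lesssim 1$. In any case $s_I\leq n^\ell$. Hence the conditional expectation of $s_I1_{A_I}$ is $\lesssim\pi(I)+1/n\lesssim\la_{|I|}$. \eop

For a small set $T$, a point $a\notin T$ and a small set $J$ disjoint from $T$, define
\begin{align*}
D(T,a)&=\Pr(A_T\mid T\cup\{a\}\subseteq X)-\pi(T),\\
D'(T,J)&=\Pr(A_T\mid T\cup J\subseteq X)-\pi(T),\\
D''(T,J)&=\Pr(A_T\mid T\cup J\subseteq X,\ J\mbox{ is marked})-\pi(T).
\end{align*}

\begin{lemma}\label{row}
Let $T$ be a small set of size $i$, and let $1\leq s\leq\ell$. Then
$$
\sum_at_aD(T,a)^2\lesssim\la_i\la_{i+1},\qquad
\sum_{|J|=s}m_J\big(D'(T,J)^2+D''(T,J)^2\big)\lesssim\la_i\la_{i+s}.
$$
\end{lemma}

\pf Condition on $T\subseteq X$. We treat the three sums together, with $s=1$ for the first. Each has the form $\sum m_\beta D_\beta^2$, where
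$$
m_\beta=\EE\xi_\beta,\qquad m_\beta D_\beta=\EE(\xi_\beta1_{A_T})-m_\beta\,\pi(T).
$$
In the three cases, $\xi_\beta$ is the indicator of $a\in X$, or $q_J$ times the indicator of $J\subseteq X$, or the indicator that $J$ lies in $X$ and is marked. By Lemma \ref{global}, $|D_\beta|\lesssim\la_{i+s}$.

For $h>0$, let $Z$ be the sum of the $\xi_\beta$ with $D_\beta\geq h$, or of those with $D_\beta\leq-h$, and put $m=\EE Z$. By (\ref{cod}) we have $E'(Z)\leq 1$. So (\ref{corr}) gives $hm\lesssim(1+\sqrt m)\la_i$. If $m\geq 1$ then $h^2m\lesssim\la_i^2$. If $0<m<1$ then $h^2m\lesssim h\la_i\lesssim\la_{i+s}\la_i$. Now sum over the $O(\ell\La)$ powers of two $h$ between $n^{-\ell-1}$ and $1$. The remaining terms contribute $O(n^{-2})=O(\la_0^2)$. \eop

\begin{lemma}\label{index}
The Hessian of $F_r$ at $(x,q)$ has at most $rL^4$ non-positive eigenvalues.
\end{lemma}

\pf The last term of $F_r$ equals $\la_0\sum t_a\log(nt_a/r)$. We regard the $t_a$ as independent variables, which can only increase the number to be bounded. Let $Q(w)$ be the second derivative of $F_r$ in the direction $\dot t_a=t_aw_a$, $\dot q_I=q_Ip_Iw_I$. The indices $\alpha,\beta$ will range over points and small sets; the point $a$ and the small set $\{a\}$ are different indices. Put
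$$
\omega_a=\la_0t_a,\qquad\omega_I=\la_{|I|}m_I,\qquad\|w\|^2=\sum_\alpha\omega_\alpha w_\alpha^2 .
$$
Since $p_I^2R''(q_I)=\vartheta(q_I)+1/q_I$, we have
\begin{equation}\label{Q}
Q(w)=\|w\|^2+\sum_I\Pr(A_I)\,q_I^2w_I^2+\sum_{\alpha\neq\beta}Q_{\alpha\beta}w_\alpha w_\beta .
\end{equation}
Define the {\em size} of a symmetric matrix $(M_{\alpha\beta})$ to be $\sum M_{\alpha\beta}^2/(\omega_\alpha\omega_\beta)$. This is the sum of the squares of its eigenvalues with respect to $\|\cdot\|$. We shall show that
\begin{equation}\label{goal}
Q(w)\geq\tfrac12\|w\|^2+M(w,w)\quad\mbox{for some $M$ of size}\ \lesssim rL^3 .
\end{equation}
If $Q\leq 0$ on a subspace of dimension $e$, then $M$ has $e$ eigenvalues $\leq-1/2$. So (\ref{goal}) gives $e\lesssim rL^3$, and hence $e\leq rL^4$.

We go through the off-diagonal entries in (\ref{Q}). Note that $1/\la_0\lesssim r$ and $\la_{i+j}=\la_i\la_j/\la_0$.

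\medskip

\noindent{\sf Case 1: Two points $a\neq b$.} By (\ref{russo}),
$$
Q_{ab}=t_at_b\Big(\frac{D(\{a\},b)}{1-t_b}+\sigma_{ab}\Big),\qquad
\sigma_{ab}=\sum_{I\ni a,b}\la_{|I|}R(q_I)\,t^{I\setminus\{a,b\}}.
$$
By Lemma \ref{row}, the first part has size $\lesssim r\la_1\la_2/\la_0^2=rL^3$. By (\ref{cod}) we have $\sigma_{ab}\lesssim\la_2$, and $F_r<1/4$ gives $\sum t_at_b\sigma_{ab}\leq\ell^2$. So the second part has size $\lesssim\la_2/\la_0^2\lesssim rL^2$.

\medskip

\noindent{\sf Case 2: A small set $I$ and a point $a$.} If $a\in I$, then $\pi(I)$ does not depend on $t_a$. So $\partial F_r/\partial q_I$ is proportional to $t_a$, by (\ref{russo}). As it vanishes at our point, $Q_{Ia}=0$. If $a\notin I$, then $Q_{Ia}=-m_It_aD(I,a)/(1-t_a)$. By Lemma \ref{row} and (\ref{mass}), these entries have size
$$
\lesssim\sum_Im_I\la_{|I|+1}/\la_0\leq L/\la_0\lesssim rL .
$$

\medskip

\noindent{\sf Case 3: Disjoint small sets $I$, $J$.} By (\ref{russo}),
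$$
Q_{IJ}=q_Iq_J\big(\Pr(A_I)-\Pr(A_I\mid J\mbox{ is marked})\big)=m_Im_J\big(D'(I,J)-D''(I,J)\big),
$$
because the mark on $J$ has no effect unless $J\subseteq X$. By Lemma \ref{row} and (\ref{mass}), these entries have size $\lesssim\sum_I\sum_sm_I\la_{|I|+s}/\la_s\lesssim 1/\la_0\lesssim r$.

\medskip

\noindent{\sf Case 4: Distinct small sets $I$, $J$ which intersect.} Fix all the random choices except the marks on $I$ and $J$, and consider the mixed second difference of the indicator of failure in these two marks. It is $1$ if there is failure without the marks and either mark alone prevents it. It is $-1$ if the two marks together prevent failure but neither does so alone. Otherwise it is $0$. Hence
$$
Q_{IJ}=q_Iq_J\big(\Pr(A_{I\cup J})-o_{IJ}\big),
$$
where $o_{IJ}=o_{JI}$ and $0\leq o_{IJ}\leq\Pr(A_I\mbox{ and }I\cup J\subseteq X\mid J\mbox{ is marked})$.

With $S=I\cap J$, Lemma \ref{global}\,$(b)$ gives
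$$
q_Iq_J\,o_{IJ}\lesssim q_Iq_J\,t^{I\cup J}\la_{|I\cup J|-1}=\frac{\omega_I\,\omega_J}{L\,\la_{|S|}\,t^S}.
$$
By (\ref{cod}), the sum of these numbers over all $J$ meeting $I$ is $\lesssim\omega_I/L$. Since $2|w_Iw_J|\leq w_I^2+w_J^2$, the terms $o_{IJ}$ contribute at least $-\frac12\|w\|^2$ to $Q(w)$.

It remains to treat the entries $q_Iq_J\Pr(A_{I\cup J})$. We have $\Pr(A_{I\cup J})^2\leq t^It^J$. So the entries in which $I$ or $J$ is not active have size at most $3q_0n^{2\ell+2}\leq 1$. For the others, consider the non-negative quadratic form
$$
G(w)=\EE\sum_{\Gamma}\Big(\sum_{I\in\Gamma}1_{A_I}\,q_Iw_I\Big)^2,
$$
where $\Gamma$ runs over the clusters. Note that $A_I\cap A_J=A_{I\cup J}$. The diagonal terms of $G$ are therefore among the terms of the first sum in (\ref{Q}). Its entries at intersecting active sets are exactly the entries which remain to be treated.

So it suffices to bound the size of the part of $G$ indexed by disjoint active sets, and to include the negative of this part in $M$. Its entries are $q_Iq_J\,\gamma_{IJ}$, where $\gamma_{IJ}$ is the probability that $A_{I\cup J}$ occurs and $I$, $J$ lie in the same cluster. By (\ref{pi}), $\gamma_{IJ}\lesssim t^It^J\la_{|I|}\la_{|J|}/\la_0$. Using Lemma \ref{cluster} and (\ref{mass}), we find that the size is
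$$
\lesssim\frac1{\la_0}\sum_{I,J}q_Iq_J\,\gamma_{IJ}
\leq\frac1{\la_0}\sum_{I\ {\rm active}}q_I\,\EE(s_I1_{A_I})
\lesssim\frac1{\la_0}\sum_I\la_{|I|}m_I\lesssim r .
$$

Thus $M$ is a sum of a bounded number of matrices of size $\lesssim rL^3$. This proves (\ref{goal}). \eop

\section{Category.}

\begin{lemma}\label{step}
Let $Z$ be a simplicial complex of dimension at most $D$. Let $f\colon T'\to T$ be a map of connected CW complexes whose homotopy fibre is $k$-connected. Then, for every map $u\colon Z\to T'$,
$$
\cat(u)\leq\cat(fu)+\lfloor D/(k+1)\rfloor .
$$
\end{lemma}

\pf Put $a=\cat(fu)$ and $b=\lfloor D/(k+1)\rfloor$. After subdivision, $Z$ is covered by the interiors of subcomplexes $Z_0,\dots,Z_a$ on each of which $fu$ is null-homotopic. Pass to the barycentric subdivision. For $0\leq i\leq b$, let $U_i$ be the set of barycentres of the simplices $\tau$ with $\lfloor\dim(\tau)/(k+1)\rfloor=i$, and let $O_i$ be the union of their open stars.

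The set $Z_j\cap O_i$ is obtained from $Z_j$ by removing the simplicial complement of $Z_j[U_i]$. So it deformation retracts onto $Z_j[U_i]$, which has dimension at most $k$. On this set $u$ lifts to the homotopy fibre of $f$, and hence $u$ is null-homotopic there.

Partitions of unity for the two covers give a map from $Z$ to the product of an $a$-simplex and a $b$-simplex. Cover this product by the sets on which a given coordinate of each factor is positive. As the product has dimension $a+b$, this cover has an open refinement consisting of $a+b+1$ families of pairwise disjoint sets. The map $u$ is null-homotopic on the inverse image of the union of each family. \eop

\noindent{\bf Proof of Theorem \ref{t2}.} We prove the bound with $4/\ell$ in place of $1/\ell$; replacing $\ell$ by $4\ell$ then gives the theorem. We may assume $k<N$, as otherwise $j$ can be the identity. Choose integers $1=k_0<\dots<k_s=k$ with $k_{i+1}\leq 2k_i$ and $s=\lceil\log_2k\rceil$. Put
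$$
r_i=C_2(k_i+2)\La^2,\qquad L=\max\big\{\La^{C_1\ell},\ (10r_s\La)^{1/\ell}\big\}.
$$
Then $L^4\leq k^{4/\ell}(\log N)^{C\ell}$. If $L>n$, the asserted bound exceeds $N$ and there is nothing to prove. So we may assume (\ref{L}). Also, (\ref{top}) holds for every $r_i$.

Identify $K$ with the set of points $(x,q)$ with $x\in K$ and all $q_I=q_0$. Push $K$ slightly towards the barycentre of $\Delta$, so that $F_{r_s}\leq 1/8$ along the track of this homotopy. Let $j$ be the resulting map. Choose $\eta>0$ so small that the functions
$$
\widetilde F_i=F_{r_i}-\eta\sum_v\log x_v\qquad(0\leq i\leq s)
$$
are at most $1/6$ on $j(K)$. Let $b\in(1/6,1/5)$ be a regular value of all of them, and put $W_i=\{\widetilde F_i\leq b\}$. These sets are compact, and
$$
W_0\supseteq W_1\supseteq\dots\supseteq W_s\supseteq j(K).
$$
The added term is non-negative, convex and independent of $q$. So Lemma \ref{index} and Proposition \ref{morse} show that $W_i$ is homotopy equivalent to a complex of dimension at most $r_iL^4$.

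Choose compact polyhedra $Y_0\supseteq\dots\supseteq Y_s$ such that $Y_i$ lies in the open set $\{F_{r_i}<1/4\}$ and contains both $W_i$ and the track of the homotopy. Triangulate $Y_0$ so that $K$ and all the $Y_i$ are subcomplexes, and put
$$
Y=\bigcup_iY_i^{(k_i+1)} .
$$
Let $\chi_i\colon Y_0\to[0,1]$ be continuous, equal to $1$ on $Y_i$ and to $0$ where $F_{r_i}\geq 1/4$. Put $r=\max_ir_i\chi_i$. Since $F_r$ is non-decreasing in $r$, Lemma \ref{extend} applies and gives a map $\varphi\colon Y\to K$. By the condition on supports, the restriction of $\varphi$ to $Y\cap K$ is linearly homotopic to the inclusion into $K$.

Now let $f$ be a map from $K$ to a $k$-type. The restriction of $f\varphi$ to $Y_s^{(k+1)}$ extends to a map $u$ on $Y_s$. The maps $u|_K$ and $f$ are homotopic on the $(k+1)$-skeleton of the subdivided $K$, and hence on $K$. Since $j$ is homotopic in $Y_s$ to the inclusion, $f\simeq uj$. Thus $f$ factors through $j\colon K\to W_s$, and $r_sL^4\leq k^{1+4/\ell}(\log N)^{C\ell}$. \eop

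\noindent{\bf Proof of Theorem \ref{t1}.} Since $\cat(K)\leq\dim(K)<N$, we may assume that $d<N$ and, taking $k=d$ in the previous proof, that $L\leq n$. We keep the notation of that proof.

Let $f_i\colon K\to T_i$ be the map to the $k_i$-th stage of a Postnikov tower of $K$. Extend the restriction of $f_i\varphi$ to $Y_i^{(k_i+1)}$ to a map $u_i\colon Y_i\to T_i$, and let $a_i$ be the category of $u_i|_{W_i}$. Then $a_0\leq r_0L^4=3C_2\La^2L^4$.

The map $T_{i+1}\to T_i$ has $k_i$-connected homotopy fibre. Its composite with $u_{i+1}$ agrees with $u_i$ on $Y_{i+1}^{(k_i+1)}$, so the two maps are homotopic on $Y_{i+1}$. Since $W_{i+1}\subseteq W_i$, Lemma \ref{step} gives
$$
a_{i+1}\leq a_i+\frac{r_{i+1}L^4}{k_i+1}\leq a_i+2C_2\La^2L^4 .
$$
As $f_s\simeq u_sj$, we get $\cat(f_s)\leq a_s\leq(2s+3)C_2\La^2L^4\leq d^{\,4/\ell}(\log N)^{C\ell}$.

Finally, the homotopy fibre of $f_s$ is $d$-connected. Applying Lemma \ref{step} to a homotopy equivalence $u\colon Z\to K$ with $\dim(Z)\leq d$, we obtain $\cat(K)\leq\cat(f_s)$. It remains to replace $\ell$ by $4\ell$. \eop

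\noindent{\bf Proof of Corollary \ref{t3}.} Apply Theorem \ref{t1} with $d=N$ and $\ell=\lceil\sqrt{\log N/\log\log N}\,\rceil$. This gives $\log^2m\leq C\log N\log\log N$. Either $\log N\geq\log^2m$, or else $\log\log N\leq 2\log\log m$. In both cases $\log N\geq c\log^2m/\log\log m$, which is $(a)$. For $(b)$, take $\ell=\lceil 2A\rceil$. Then $\sqrt m\leq(\log N)^{3CA}$. \eop

\noindent{\bf Proof of Corollary \ref{t4}.} Each of these spaces is connected and has cup-length at least $m$ over $\mathbb{Z}_2$. Each is homotopy equivalent to a simplicial complex of dimension at most $m^{A+3}\leq m^{4A}$. So Corollary \ref{t3}\,$(b)$ applies. \eop

{\footnotesize
\begin{thebibliography}{99}

\bibitem{aak}
K. Adiprasito, S. Avvakumov, R. Karasev, A subexponential size triangulation of $\RR P^n$, {\em Combinatorica} {\bf 42} (2022) 1--8.

\bibitem{am}
P. Arnoux, A. Marin, The K\"{u}hnel triangulation of the complex projective plane from the view point of complex crystallography, Part II, {\em Mem. Fac. Sci. Kyushu Univ. Ser. A} {\bf 45} (1991) 167--244.

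\bibitem{bd}
B. Bagchi, B. Datta, Combinatorial triangulations of homology spheres, {\em Discrete Math.} {\bf 305} (2005) 1--17.

\bibitem{d}
A. Dranishnikov, The Lusternik--Schnirelmann category and the fundamental group, {\em Algebr. Geom. Topol.} {\bf 10} (2010) 917--924.

\bibitem{fknp}
K. Frankston, J. Kahn, B. Narayanan, J. Park, Thresholds versus fractional expectation-thresholds, {\em Ann. of Math.} {\bf 194} (2021) 475--495.

\bibitem{f}
F. Frick, K. Hosseini, E. Myzelev, A. Narnapatti, A. Vasileuski, A topological Figiel--Lindenstrauss--Milman theorem and its applications, arXiv:2609.10402 (2026).

\bibitem{gmp}
D. Govc, W. Marzantowicz, P. Pave\v{s}i\'{c}, Estimates of covering type and the number of vertices of minimal triangulations, {\em Discrete Comput. Geom.} {\bf 63} (2020) 31--48.

\bibitem{kllm}
P. Keevash, N. Lifshitz, E. Long, D. Minzer, Hypercontractivity for global functions and sharp thresholds, {\em J. Amer. Math. Soc.} {\bf 37} (2024) 245--279.

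\bibitem{kv}
J. H. Kim, V. H. Vu, Concentration of multivariate polynomials and its applications, {\em Combinatorica} {\bf 20} (2000) 417--434.

\bibitem{mc}
C. McDiarmid, On the method of bounded differences, in: {\em Surveys in Combinatorics 1989}, Cambridge Univ. Press, Cambridge, 1989, 148--188.

\bibitem{m}
J. Milnor, {\em Morse Theory}, Princeton Univ. Press, Princeton, 1963.

\bibitem{su}
E. Subag, Following the ground states of full-RSB spherical spin glasses, {\em Comm. Pure Appl. Math.} {\bf 74} (2021) 1021--1044.

\bibitem{t}
M. Talagrand, How much are increasing sets positively correlated?, {\em Combinatorica} {\bf 16} (1996) 243--258.

\end{thebibliography}
}

\end{document}
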